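# Exotic little discs operads and phantom automorphisms of $E_d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d\ge3$, we prove that the little $d$-discs operad is determined by its finite arity truncations if and only if $d\not\equiv3\pmod4$. We also prove that $\mathrm{Aut}(E_d)$ has an uncountable homotopy group for every $d\ge5$, answering a question of Kupers. As an application, there are uncountably many inequivalent $\infty$-operads $P$ with $P\otimes E_1\simeq E_4$. The proofs rest on a congruence, at every large prime, for a characteristic class built from polygons.

## 1. Introduction

An $\infty$-operad is *reduced* if it has one colour and its spaces of nullary and unary operations are contractible. Write $P_{\le k}$ for its truncation to arities at most $k$.

Barkan [Ba] proved that $E_d$-monoids in a complete $(n,1)$-category depend only on arities at most $n+2$; see [DL, Li] for further developments. We ask what arity approximation loses when there is no bound on homotopical degree. Do the truncations of $E_d$ determine it? Do they detect its automorphisms?

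**Previous results.**

- Göppl and Weiss [GW] showed that $\mathrm{Aut}(E_d)$ is the homotopy limit of the spaces $\mathrm{Aut}((E_d)_{\le k})$, and described the layers of this tower.
- For maps $E_{d'}\to E_d$ with $d-d'\ge3$, the corresponding tower stabilises in each degree and commutes with rationalisation [FTW1]. These estimates say nothing when $d'=d$.
- Horel [Ho] proved that $\mathrm{Aut}(E_2)\simeq O(2)$.
- Fresse, Turchin and Willwacher [FTW1, FW2] computed the automorphisms of the rationalisation $E_d^{\mathbb Q}$ in terms of graph homology.
- Krannich and Kupers [KK1] proved a dichotomy: either the homotopy groups of $\mathrm{Aut}(E_d)$ agree rationally with those of $\mathrm{Aut}(E_d^{\mathbb Q})$, or some of them are uncountable.

Kupers [Ku, Question 4.7] asks whether any homotopy group of $B\mathrm{Aut}(E_d)$ is uncountable, and raises the related question of whether the tower is Mittag-Leffler.

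**New results.** Throughout, $d\ge3$.

**Theorem A.** Consider reduced $\infty$-operads $P$ such that $P_{\le k}\simeq(E_d)_{\le k}$ for every $k$. If $d\not\equiv3\pmod4$, every such $P$ is equivalent to $E_d$. If $d\equiv3\pmod4$, there are uncountably many pairwise inequivalent such $P$.

**Theorem B.** For $0\le i\le d-3$, the kernel of
$$\pi_i\mathrm{Aut}(E_d)\longrightarrow\lim_k\pi_i\mathrm{Aut}((E_d)_{\le k})$$
is uncountable if $i+d\equiv2\pmod4$, and trivial otherwise. In particular, $\mathrm{Aut}(E_d)$ has an uncountable homotopy group for every $d\ge5$. It has uncountably many components for $d=6,10,14,\dots$.

**Corollary C.** Let $d\equiv3\pmod4$ and let $P$ be any operad as in Theorem A.

1. For every finite $n$ and every complete $(n,1)$-category $\mathcal C$, there is an equivalence $\mathrm{Mon}_P(\mathcal C)\simeq\mathrm{Mon}_{E_d}(\mathcal C)$ over $\mathcal C$.
2. The Boardman–Vogt tensor product satisfies $P\otimes E_1\simeq E_{d+1}$. Thus $E_1$ cannot be cancelled from a tensor product of reduced operads.

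These results follow from the next theorem. It says that no nonzero multiple of a polygon class in graph homology, with at least three sides, comes from $E_d$ itself.

**Theorem D.** The map $\pi_i\mathrm{Aut}(E_d)\to\pi_i\mathrm{Aut}(E_d^{\mathbb Q})$ is zero for $1\le i\le d-2$. Its image on $\pi_0$ has order two.

**Method.** To a family of $E_d$-operads over a sphere we attach integers $c_N$, using operations of arity at most $N$ (§3). They are homotopical versions of Kontsevich's configuration space integral for a polygon [Ko2]; compare [Ch] for trivalent graphs. The freeness of the $\mathbb Z/p$-action on $E_d(p)$ forces $p\mid c_p$ for all large primes $p$ (§4). A computation in the graph model shows that $c_N$ detects the rational polygon class and is independent of $N$ up to sign (§5). This proves Theorem D. The other results are deduced in §§6–7.

## 2. Conventions and quoted results

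Write $E=E_d$. Mapping spaces are derived, and limits and colimits of spaces are homotopy limits and colimits.

Unital $\infty$-operads are complete Segal presheaves on the category of closed trees. Truncation is restriction to trees whose vertices have at most $k$ inputs [GW, DL]. Hence the $\infty$-category of reduced operads is the limit of its truncated versions. Truncation has a fully faithful right adjoint [DL]. The resulting localisation $R_k$ satisfies
$$(R_kP)(V)=\lim_{V'\subseteq V,\ |V'|\le k}P(V'),$$
and similarly with colours.

We also use strict models with $P(0)=P(1)=*$. Imposing $P(0)=*$ does not change derived mapping spaces [FTW2; see also HKK]. One then arranges $P(1)=*$ functorially, by replacing a Reedy fibrant $P$ with the suboperad of fibres of $P(r)\to P(1)^r$.

The *degree* of an endomorphism is its degree on $E(2)\simeq S^{d-1}$. Let $G$, $G^{\mathbb Q}$, $G_k$, $G_k^{\mathbb Q}$ be the spaces of degree one automorphisms of $E$, $E^{\mathbb Q}$, $E_{\le k}$, $E^{\mathbb Q}_{\le k}$, where $k\ge2$. A reflection of $\mathbb R^d$ gives an involution of $E$ of degree $-1$.

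**(F1) Configuration spaces** (see [Co]). The space $E(r)$ is simply connected. Its cohomology is torsion-free and vanishes above degree $(d-1)(r-1)$. It is generated by classes $\omega_{ab}$ of degree $d-1$, pulled back from arity two. The homology operad is generated by its binary operations and the nullary operation. The rational homotopy of $E(r)$ is generated by $\pi_{d-1}$ under Whitehead products.

**(F2) Layers** [GW; KK1, §7]. Let $O,P$ be reduced. Let $\partial O(r)$ be the colimit of the spaces of $O$-labelled trees, over the finite poset of trees with $r$ leaves and at least two nodes, each with at least two inputs. Let $M_rP=\lim_{V\subsetneq\{1,\dots,r\}}P(V)$. Then $\mathrm{Map}(O_{\le r},P_{\le r})\to\mathrm{Map}(O_{\le r-1},P_{\le r-1})$ is naturally a pullback of
$$\mathrm{Map}_{\Sigma_r}(O(r),P(r))\to\mathrm{Map}_{\Sigma_r}(\partial O(r),P(r))\times_{\mathrm{Map}_{\Sigma_r}(\partial O(r),M_rP)}\mathrm{Map}_{\Sigma_r}(O(r),M_rP).$$
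The pair $(E(r),\partial E(r))$ is the Fulton–MacPherson manifold with its boundary, a finite free $\Sigma_r$-CW pair.

**(F3) Rational automorphisms** [FW2]. Every degree in $\mathbb Q^\times$ is realised by an automorphism of $E^{\mathbb Q}$, and $\pi_iG^{\mathbb Q}\cong H_i(\mathsf{GC}_d^2)$. For $i=0$ the group law is the Baker–Campbell–Hausdorff product.

By [Wi, Proposition 3.4], this homology has two parts. The first has one copy of $\mathbb Q$ in degree $d-j$ for each $j\equiv2d+1\pmod4$, represented by the $j$-gon. The second comes from at least trivalent graphs. In loop order $g\ge2$ these have degree at least $g(d-3)+3\ge d$.

Call $m$ **critical** if $1\le m\le d-2$ and $m+d\equiv0\pmod4$. It follows that, for $1\le m\le d-1$,
$$\pi_mBG^{\mathbb Q}\cong\begin{cases}\mathbb Q&m\text{ critical},\\0&\text{otherwise.}\end{cases}\tag{1}$$

**(F4) Towers.** We use the Milnor exact sequences, including the bijection $\pi_0\lim_kY_k\cong\lim^1_k\pi_1Y_k$ for a tower of pointed connected spaces [BK, IX.3]. A tower of groups is *Mittag-Leffler* if the images of the higher terms in each fixed term stabilise. For a tower of countable groups, $\lim^1$ is a point if the tower is Mittag-Leffler, and is uncountable otherwise [MM, Theorem 2].

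## 3. Polygon numbers

Fix $N\ge3$. Let $\mathfrak A_N$ be the alternating group, and put
$$S=S^{d-1},\qquad t=(d-1)(N-1),\qquad D=t-1.$$

### 3.1 Polygons and shapes

A *polygon* is a nonempty subset $I\subseteq\{1,\dots,N\}$ with a cyclic order. We view it as an oriented cycle with edge set $I$ and vertex set $V(I)$. Passing to a subset contracts the omitted edges. Write $I^c$ for the complement of $I$.

Let $X$ be the cell complex with one simplex
$$\Delta^I=\Big\{s\in\mathbb R_{\ge0}^I:\sum s_e=1\Big\}$$
for each polygon, the face $s_e=0$ being $\Delta^{I\setminus e}$. This is a labelled version of Kontsevich's polygon model of $BU(1)$ [Ko1].

A *tree* on a finite set $V$ is a collection of nonempty subsets of $V$ such that:

- any two members are nested or disjoint;
- the minimal members, called *leaves*, partition $V$;
- $V$ is a non-minimal member, called the *root*.

The non-minimal members are the *nodes*. The set $\mathrm{ch}(v)$ of children of a node $v$ has at least two elements.

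A *shape* is a pair $q=(I,T)$, where $|I|\ge2$ and $T$ is a tree on $V(I)$ in which no leaf contains both ends of an edge. Let $\Box_q$ be the polytope of height functions
$$h:\{\text{nodes}\}\to[0,1],\qquad h(\text{root})=1,\qquad h(w)\le h(v)\ \text{ for }w\subseteq v.$$
Its dimension is one less than the number of nodes, so at most $|I|-2$. Its facets are given by $h(w)=h(\text{parent of }w)$ for a non-root node $w$, and by $h(w)=0$ for a minimal non-root node $w$.

Each face of $\Box_q$ is $\Box_{q'}$ for a shape $q'$, obtained from an interior point $h$ of that face as follows:

1. Merge each node of positive height with its parent if their heights agree.
2. Turn each maximal node of height zero into a leaf, and contract the edges having both ends in it.

Distinct faces give distinct shapes. The polytopes therefore form a finite regular cell complex $U$, on which $\Sigma_N$ acts. A point of $U$ is a polygon with an ultrapseudometric of diameter one on its vertices that is positive on its edges.

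For a strict reduced operad $P$, put
$$P_q=\prod_{v\text{ node}}P(\mathrm{ch}(v))\times P(2)^{I^c}.$$
Each $e\in\{1,\dots,N\}$ gives a map $\pi_e:P_q\to P(2)$. For $e\in I^c$ it is the projection. For $e\in I$, take the smallest node containing both ends of $e$, and restrict its label to the two children containing the tail and the head.

For a face $q'$ of $q$, define $P_q\to P_{q'}$ by composing the labels of merged nodes, recording $\pi_e$ for each contracted edge $e$, and discarding the labels of height zero. Since $P(0)=P(1)=*$, restricting a composite to two inputs is the same as restricting the label of the node where those inputs meet. Hence these maps are functorial and commute with every $\pi_e$. Define
$$W(P)=\operatorname*{colim}_qP_q.$$
This is a homotopy invariant functor from reduced operads to $\Sigma_N$-spaces over $P(2)^N$.

For a diagram $M$ of chain complexes indexed in the same way, write
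$$\mathrm{Tot}(M)=\bigoplus_q\mathrm{or}(\Box_q)\otimes M_q$$
for the cellular total complex. Here the orientation line $\mathrm{or}(\Box_q)$ has degree $\dim\Box_q$. This complex computes the homotopy colimit of $M$, naturally and equivariantly.

### 3.2 Fundamental chains

Let $\mathrm{FM}$ be the Fulton–MacPherson model of $E$. For $|V|\ge2$, the interior of $\mathrm{FM}(V)$ is the configuration space of $V$ in $\mathbb R^d$ modulo translations and dilations. Its closed strata are the products $\mathrm{FM}_T=\prod_v\mathrm{FM}(\mathrm{ch}(v))$, where $T$ is a tree whose leaves are singletons.

The oriented strata, with the boundary operator, span a dg operad $\mathcal L$. It is freely generated by the fundamental chains $l_r$ of $\mathrm{FM}(r)$, $r\ge2$, and is the operad of suitably shifted $L_\infty$-algebras [GJ].

For a polygon with $|I|\ge2$, consider
$$M_I=\Big\{(s,u)\in\operatorname{int}\Delta^I\times S^N:\ \sum_{e\in I}s_eu_e=0\Big\},$$
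where $S^N$ denotes the $N$-fold product of $S$. The equation is transverse, because its left side is a submersion on $\mathbb R_{>0}^I\times S^N$ that is homogeneous in $s$.

Fix orientations of $S$ and $\mathbb R^d$. An orientation of $\Delta^I$ then orients $M_I$, and this rule is $\mathfrak A_N$-equivariant. If $|I|\ge3$, allowing $s_e=0$ adds a boundary $M_{I\setminus e}$. Its orientation sign is the incidence number $[I:I\setminus e]$ in $X$.

Recording the lengths and directions of the sides identifies the interior of $\mathrm{FM}(V(I))\times S^{I^c}$ with a dense open subset of $M_I$. We orient it accordingly.

Attaching an external collar decomposes $\mathrm{FM}(V)$, up to homeomorphism, into pieces
$$[0,1]^{\{\text{non-root nodes of }T\}}\times\mathrm{FM}_T.$$
This is the Boardman–Vogt construction; see [Sa]. Denote the cube coordinates by $\rho_w$. The face $\rho_w=1$ is glued to the corresponding boundary stratum of the piece in which $w$ is merged with its parent. The faces $\rho_w=0$ make up the boundary stratum $\mathrm{FM}(V/w)\times\mathrm{FM}(w)$.

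The formula $\rho_w=h(w)/h(\text{parent of }w)$ identifies the open cube with the interior of $\Box_{(I,T)}$. Each oriented piece therefore defines an element
$$\mu_{I,T}\in\mathrm{or}(\Box_{(I,T)})\otimes\bigotimes_v\mathcal L(\mathrm{ch}(v))\otimes\mathcal L(2)^{\otimes I^c}$$
of degree $D+|I|-1$. Put $\mu_I=\sum_T\mu_{I,T}$, summed over trees with singleton leaves. Put $\mu_I=0$ if $|I|=1$.

**Lemma 3.1.** In the boundary of $\mu_I$:

(a) The terms from facets $h(w)=h(\text{parent of }w)$ cancel the terms from the differential of $\mathcal L$.

(b) For each edge $e$, the terms from facets $h(w)=0$, where $w$ is the pair of ends of $e$, sum to $[I:I\setminus e]\,\mu_{I\setminus e}$.

The remaining terms, called *degenerate*, come from facets $h(w)=0$ where $w$ is a non-adjacent pair or $|w|\ge3$.

*Proof.* The terms in (a) are interior walls in a decomposition of an oriented manifold. Each wall occurs twice, with opposite orientations.

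For $|I|\ge3$, the terms in (b) form the collar decomposition of $\mathrm{FM}(V(I\setminus e))\times S\times S^{I^c}$, with its boundary orientation. Generically this is the boundary $s_e=0$ of $M_I$, which gives the sign. For $|I|=2$ both sides of (b) vanish. ∎

### 3.3 The transfer

Let $R$ be $\mathbb Z$ or $\mathbb Q$. An *$R$-oriented operad* is a reduced operad $P$ with an isomorphism of operads $H_*(P;R)\cong H_*(\mathrm{FM};R)$. By (F1), the orientation-preserving automorphisms of $E$ and $E^{\mathbb Q}$ form $G$ and $G^{\mathbb Q}$.

There is a dg operad map $\mathcal L\to H_*(\mathrm{FM};R)$ sending $l_2$ to $[S]$ and the other generators to zero. The only relation to check is that $\partial\mathrm{FM}(3)$ is null-homologous in $\mathrm{FM}(3)$, which is clear.

Apply this map to $\mu_I$. The degenerate boundary terms vanish. Indeed, if $|w|\ge3$ the label of $w$ is zero, and if $w$ is a non-adjacent pair its label $[S]$ is mapped to the homology of a point. Lemma 3.1 therefore gives the first map in the zigzag
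$$C_*(X;R)[D]\to\mathrm{Tot}\big(H_t(P_\bullet;R)[t]\big)\xleftarrow{\ \simeq\ }\mathrm{Tot}\big(\tau_{\ge t}C_*(P_\bullet;R)\big)\to\mathrm{Tot}\,C_*(P_\bullet;R).$$
The middle map is a quasi-isomorphism because, by (F1), no $P_q$ has homology above degree $t$. The last complex computes $C_*(W(P);R)$. All the maps are $\mathfrak A_N$-equivariant and natural in the oriented operad $P$.

A *family* over a space $B$ is a functor $b\mapsto P_b$ from the $\infty$-groupoid $B$ to oriented operads. Put $W_B=\operatorname{colim}_BW(P_b)$. Taking colimits in the zigzag gives an equivariant transfer
$$\mathrm{tr}:C_*(B\times X;R)[D]\longrightarrow C_*(W_B;R).$$
For each subgroup $\Pi\le\mathfrak A_N$ it induces a map on Borel cohomology,
$$\textstyle\int:H_\Pi^{*+D}(W_B)\longrightarrow H_\Pi^*(B\times X).$$
This map is $H^*(B\Pi)$-linear. It commutes with restriction to subgroups, change of coefficients and pullback in $B$.

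### 3.4 The invariant

Suppose $B$ is a finite complex of dimension at most $d-2$. The total space of the fibration with fibres $P_b(2)$ has a unique class $\omega\in H^{d-1}$ restricting to the preferred generator on each fibre. Put
$$\Theta=\pi_1^*\omega\cdots\pi_N^*\omega\in H^{D+d}(W_B;R).$$

Fix a critical $m$ and write
$$j=d-m+1=2n+1.$$
Thus $j\ge3$ and $j\equiv2d+1\pmod4$. Assume $N\ge j+2$.

Since $j$ is odd, listing the edges of a $j$-gon in cyclic order orients its simplex. Let $\zeta\in C_{2n}(X)$ be the sum of the $(j-1)!$ polygons with edge set $\{1,\dots,j\}$, oriented in this way. Its boundary is a $\Sigma_j$-invariant sum of $(j-1)$-gons. Rotating an even polygon reverses the orientation of its simplex, so every such sum is zero. Thus $\zeta$ is a cycle.

For a family over $S^m$, define the **polygon number**
$$c_N=\big\langle\Theta,\ \mathrm{tr}([S^m]\times\zeta)\big\rangle\in R.$$
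It is the value of the natural characteristic class $(\int\Theta)/\zeta\in H^m(B;R)$. Naturality for the pinch map $S^m\to S^m\vee S^m$ shows that it defines homomorphisms
$$c_N:\pi_mBG\to\mathbb Z,\qquad c_N:\pi_mBG^{\mathbb Q}\to\mathbb Q.$$
They are compatible with rationalisation, because the transfer is natural for $P\to P^{\mathbb Q}$.

## 4. The congruence

**Proposition 4.1.** For every prime $p\ge j+2$, the homomorphism $c_p:\pi_mBG\to\mathbb Z$ takes values in $p\mathbb Z$.

*Proof.* Take $N=p$ and $B=S^m$, and use coefficients $\mathbb Z_{(p)}$.

The class $\Theta$ is pulled back from the bottom cohomology of $K(\mathbb Z,d-1)^{\wedge p}$ along an equivariant map. The group $\mathfrak A_p$ acts trivially on this bottom group, so $\Theta$ lifts to an $\mathfrak A_p$-equivariant class. Using this lift, put
$$x=\Big(\int\Theta\Big)\Big/[S^m]\in H^{2n}_{\mathfrak A_p}(X).$$
Then $c_p=\pm\langle x,\zeta\rangle$, so it suffices to show that $x$ is divisible by $p$.

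Let $Z\le\mathfrak A_p$ be generated by the cycle $(1\,2\cdots p)$. It fixes the barycentre of the simplex of the polygon $(1,2,\dots,p)$. Restriction to that point gives
$$\mathrm{res}:H^{2n}_{\mathfrak A_p}(X)\to H^{2n}(BZ)=\mathbb Z/p.$$

*Step 1: the source is a cyclic $\mathbb Z_{(p)}$-module.* A polygon with $k\le j$ edges has stabiliser contained in $\mathbb Z/k\times\Sigma_{p-k}$, whose order is prime to $p$. In the spectral sequence of the skeletal filtration, total degree $2n$ therefore receives only the invariant cellular $2n$-cochains. These form a cyclic module, since $\mathfrak A_p$ acts transitively on $j$-gons.

*Step 2: $\mathrm{res}$ is surjective.* A point $s\in\Delta^I$ determines an oriented circle of length one, made of arcs of lengths $s_e$. These circles form an equivariant principal circle bundle over $X$. At our fixed point, $Z$ acts on the fibre by rotation through $1/p$. The $n$th power of the equivariant Euler class thus restricts to a generator of $H^{2n}(BZ)$.

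By Steps 1 and 2, the kernel of $\mathrm{res}$ consists exactly of the multiples of $p$.

*Step 3: $\mathrm{res}(x)=0$.* We first show that $H_Z^*(W(E))$ vanishes in high degrees. Filter by the cells of $U$. A free orbit of cells contributes in only finitely many degrees.

Suppose a shape $(I,T)$ is fixed by $Z$. Then $|I|=p$, and $Z$ acts transitively on $V(I)$. The children of the root form an invariant partition with at least two blocks. Since $p$ is prime, the blocks are singletons. So this shape is a $0$-cell, and it contributes the cohomology of
$$E(p)_{hZ}\simeq\mathrm{Conf}_p(\mathbb R^d)/Z,$$
a finite-dimensional manifold. This proves the vanishing. (The same finiteness is used, for another purpose, in [HKK].)

As $B$ is finite, $H_Z^*(W_B)$ also vanishes in high degrees. So a power of the generator $u\in H^2(BZ)$ annihilates $\Theta$. By linearity of $\int$, it annihilates $\mathrm{res}(x)$. Multiplication by $u$ is injective on $H^{>0}(BZ)$, and $n\ge1$. Hence $\mathrm{res}(x)=0$. ∎

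## 5. Rational polygon numbers

**Proposition 5.1.** There is $\gamma\in\pi_mBG^{\mathbb Q}$ such that $c_N(\gamma)=\pm(j-1)!$ for all $N\ge j+2$.

### 5.1 The graph model

Let $\mathsf{Gr}$ be Kontsevich's graph cooperad [Ko3], in the version allowing bivalent internal vertices [FW2, §§5, 7].

The complex $\mathsf{Gr}(r)$ is spanned by graphs without tadpoles, having $r$ numbered external vertices and any number of unnumbered internal vertices. Internal vertices are at least bivalent, and each component contains an external vertex. Edges have degree $d-1$, internal vertices have degree $-d$, and reversing an edge gives the sign $(-1)^d$. The product glues graphs along their external vertices, and the cocompositions contract subgraphs. The nullary operation corresponds to adding an isolated external vertex.

We use three standard facts.

**(G1)** The graded commutative algebra $\mathsf{Gr}(r)$ is free on the *internally connected* graphs, those that are connected after the external vertices are removed as points. The differential $\partial$ lowers the number of edges. The cohomology is $H^*(E(r);\mathbb Q)$, with $\omega_{ab}$ represented by an edge [Ko3; Wi, §3].

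**(G2)** The quotient of $\mathsf{Gr}$ by graphs with a bivalent internal vertex is quasi-isomorphic to $\mathsf{Gr}$. Its Sullivan realisation is $E^{\mathbb Q}$ [FW1, FW2].

**(G3)** Let $\mathsf{Gra}$ be the operad of graphs with only external vertices, and let $A$ be a graded commutative $\mathbb Q$-algebra. Given a dg operad map $z:\mathcal L\to\mathsf{Gra}\otimes A$, operadic twisting defines a differential on the operad of graphs with internal vertices. It also lifts $z$ to a dg operad map $\tau$ from $\mathcal L$ to this twisted operad. The element $\tau(l_r)$ is obtained from the elements $z(l_{r+a})$, $a\ge0$, by making $a$ vertices internal [Wi, Appendix I; DW]. If $z$ sends $l_2$ to the edge and the other generators to zero, the dual of $\mathsf{Gr}$ is a dg suboperad of the twisted operad.

Let $L$ be the signed sum of the labelled $j$-gons. It is a nonzero graph cocycle because $j\equiv2d+1\pmod4$ [Wi, Proposition 3.4]. Put $A=\mathbb Q[\varepsilon]/(\varepsilon^2)$, with $\varepsilon$ of cohomological degree $m$. The cocycle condition says that
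$$z(l_2)=\text{edge},\qquad z(l_j)=\varepsilon L,\qquad z(l_r)=0\ \text{ otherwise}$$
defines a dg operad map.

Inserting polygons, or inserting into them, preserves the valence and connectedness conditions above. Twisting and dualising therefore give a dg cooperad
$$\widetilde{\mathsf F}=(A\otimes\mathsf{Gr},\ \partial+\varepsilon\partial_L)$$
over $A$. Explicitly, $\partial_L$ is a signed sum of three kinds of operation, with inadmissible results set to zero:

1. contract an induced $j$-gon whose vertices are all internal;
2. contract an induced $j$-gon with exactly one external vertex;
3. delete $j-1$ internal vertices with their incident edges, if collapsing all the other vertices to a point leaves a $j$-gon.

Each operation takes place within one internally connected factor. So $\partial_L$ is a derivation, and it commutes with adding isolated external vertices. It lowers the number of edges and kills graphs without internal vertices. Hence $\widetilde{\mathsf F}$ is a cooperad in cofibrant commutative dg $A$-algebras.

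To make it reduced, put
$$\mathsf F(r)=\widetilde{\mathsf F}(r)\otimes_{\widetilde{\mathsf F}(1)^{\otimes r}}A.$$
This is dual to the reduction in §2. It kills the internally connected factors attached to only one external vertex. The quotient map is a quasi-isomorphism, since $\widetilde{\mathsf F}(r)$ is a relative cell algebra over $\widetilde{\mathsf F}(1)^{\otimes r}\simeq A$.

By (G3), the $A$-linear functionals $\tau(l_r)$, $r\ge2$, have the following values on graphs:

$(*)$ The value is $1$ on the single edge in arity two. It is a multiple of $\varepsilon$ on each $j$-gon passing through all the external vertices, and equals $\pm\varepsilon$ on such a polygon when $r=j$. It is zero on every other graph.

In particular these functionals descend to $\mathsf F$. They give a dg operad map from $\mathcal L$ to the $A$-linear dual of $\mathsf F$.

### 5.2 The family

Let $B$ be a finite triangulation of $S^m$, and let $\Omega$ denote polynomial forms. Choose $\alpha\in\Omega^m(B)$ of integral one. Then $\varepsilon\mapsto\alpha$ is a quasi-isomorphism $A\to\Omega(B)$.

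Define a simplicial set $Y(r)$ whose $a$-simplices are pairs
$$\big(\sigma\in B_a,\ \ f:\mathsf F(r)\to\Omega(\Delta^a)\big),\qquad f(\varepsilon)=\sigma^*\alpha,$$
with $f$ a map of dg algebras. Cofibrancy makes $Y(r)\to B$ a Kan fibration. These fibrations form a reduced operad over $B$, whose fibre is the realisation of $\mathsf F/\varepsilon$.

Realisation preserves quasi-isomorphisms between cofibrant $\mathbb Z$-graded dg algebras, since it computes the derived mapping space to $\mathbb Q$ [Hi]. By (G2), the fibre is therefore $E^{\mathbb Q}$. Comparison with a minimal Sullivan model also shows that the tautological map from $\mathsf F(r)/\varepsilon$ to forms on the fibre is a quasi-isomorphism.

Orient the family by the edge class $\omega$. Since all degrees are realised by (F3), the fibre is equivalent to $E^{\mathbb Q}$ as an oriented operad. Let $\gamma\in\pi_mBG^{\mathbb Q}$ classify this family. It does not depend on $N$.

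### 5.3 Proof of Proposition 5.1

Form $Y_q$ and $\mathsf F_q$ as in §3.1, using fibre products over $B$ and tensor products over $A$. The tautological maps $\mathsf F_q\to\Omega(Y_q)$ are natural in $q$. They are quasi-isomorphisms by Leray–Hirsch, because monomials in the edge classes give an $A$-basis for the cohomology of both sides. Thus $H^*(W_B;\mathbb Q)$ is computed by the cellular total complex
$$\mathcal T=\bigoplus_q\mathrm{or}(\Box_q)^\vee\otimes\mathsf F_q.$$
The same holds over any subcomplex of $U$. The class $\Theta$ is represented by the cochain equal to $\prod_e\pi_e^*\omega$ on each $0$-cell and zero on the other cells.

*A cycle.* Applying $\tau$ to $\mu_I$ gives an $A$-linear functional $\Phi_I:\mathcal T\to A$. We claim that the degenerate terms of Lemma 3.1 again vanish.

Such a term evaluates $\tau(l_{|w|})$ on products of graphs pulled back from arity two, one for each edge of $I$ with both ends in $w$. These edges form a forest on $w$, since $w\ne V(I)$. If $w$ is a non-adjacent pair, the product has no edges. If $|w|\ge3$, the product is disconnected or has an external cut vertex. In both cases its value is zero by $(*)$.

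So $I\mapsto\Phi_I$ is a chain map. Let $U'\subseteq U$ consist of the shapes with $|I|\le j$, and let $W_B'$ be the corresponding part of $W_B$. The coefficient of $\varepsilon$ in $\Phi_\zeta$ defines a class
$$\xi\in H_{D+d}(W'_B;\mathbb Q).$$

*Comparison with the transfer.* By construction, $\mathrm{tr}([B]\times\zeta)$ is also defined in this group. The complex $U'$ has dimension $j-2$, and no $Y_q$ has rational homology above degree $m+t$. Since $(j-2)+(m+t)=D+d$, passing to the top cells gives an injection
$$H_{D+d}(W'_B;\mathbb Q)\hookrightarrow\bigoplus_{q\in U',\ \dim\Box_q=j-2}H_{m+t}(Y_q;\mathbb Q).$$
The group $H^{m+t}(Y_q;\mathbb Q)$ is $\varepsilon$ times the top cohomology of the fibre. So the image of $\xi$ depends only on $\tau$ modulo $\varepsilon$.

Modulo $\varepsilon$, the map $\tau$ sends $l_2$ to the fundamental class of $S$ and the other generators to zero. This is the map used to define the transfer. Hence $\xi=\pm\mathrm{tr}([B]\times\zeta)$.

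*Evaluation.* Let $I$ be a $j$-gon. Since $\Theta$ is supported on $0$-cells, only the tree with one node contributes to $\Phi_I(\Theta)$. By $(*)$,
$$\Phi_I(\Theta)=\pm\,\tau(l_j)(\omega_{12}\omega_{23}\cdots\omega_{j1})\cdot\tau(l_2)(\omega)^{N-j}=\pm\varepsilon.$$
The sign is the same for all summands of $\zeta$. Indeed, they lie in one $\mathfrak A_N$-orbit of oriented simplices, $\mu$ is equivariant, and $\Theta$ is invariant. Therefore $c_N(\gamma)=\pm(j-1)!$. ∎

### 5.4 Proof of Theorem D

We show that $\pi_mBG\to\pi_mBG^{\mathbb Q}$ is trivial for $1\le m\le d-1$. By (1), we may assume that $m$ is critical. The target is then $\mathbb Q$, and it is spanned by $\gamma$ by Proposition 5.1.

Suppose $y\in\pi_mBG$ maps to $\lambda\gamma$. For every prime $p\ge j+2$, Propositions 4.1 and 5.1 give
$$\lambda\,(j-1)!=\pm c_p(y)\in p\mathbb Z.$$
Hence $\lambda=0$. The statement about $\pi_0$ follows because $\pi_0\mathrm{Aut}(E)$ is generated by $\pi_0G$ and a reflection. ∎

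## 6. The arity tower

At each finite stage, in contrast with Theorem D, every rational automorphism of degree one has an integral power. We prove this by the Postnikov induction familiar from Sullivan's work on spaces [Su].

**Lemma 6.1.** For $k\ge2$ and $i\ge0$, let $\rho:\pi_iG_k\to\pi_iG_k^{\mathbb Q}$ be rationalisation.

(a) The source is countable and the kernel is finite.

(b) Every element of the target has a positive power in the image.

(c) The target is torsion-free and divisible, and every descending chain of divisible subgroups in it stabilises.

*Proof.* Let $Q_s$ be the $s$th Postnikov truncation of the presheaf $E_{\le k}$, and let $\pi_s$ be its $s$th homotopy presheaf. Both $Q_s$ and $K(\pi_s,a)$ are reduced truncated operads. Put
$$h_s^a=\pi_0\mathrm{Map}(Q_{s-1},K(\pi_s,a)).$$

Apply (F2) to the spectrum $K(\pi_s,\bullet)$. It assembles these groups, through finitely many long exact sequences, from Borel cohomology groups of $\Sigma_r$-spaces. The spaces have finitely generated homology in each degree, and the coefficients are finitely generated. So $h_s^a$ is finitely generated, and the corresponding group for $E^{\mathbb Q}$ is $h_s^a\otimes\mathbb Q$.

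Let $\Gamma_s\subseteq\mathrm{Aut}(Q_s)$ consist of the components acting trivially on homotopy presheaves. Define $\Gamma_s^{\mathbb Q}$ likewise. Both are contractible for $s=1$. All the spaces $E(r)$ are simply connected, so $Q_s\to Q_{s-1}$ is classified by a class $\kappa\in h_s^{s+1}$ [HTT, §7.2.2]. This gives the usual exact sequence
$$\cdots\to h_s^{s-i}\to\pi_i\Gamma_s\to\pi_i\Gamma_{s-1}\to\cdots\to h_s^s\to\pi_0\Gamma_s\to\mathrm{Stab}(\kappa)\to1,$$
where the stabiliser is taken in $\pi_0\Gamma_{s-1}$. It maps to the analogous rational sequence.

For $i\ge1$, induction and the five lemma show that $\pi_i\Gamma_s$ is finitely generated and that $\pi_i\Gamma_s^{\mathbb Q}=\pi_i\Gamma_s\otimes\mathbb Q$. This gives (a)–(c) for these groups.

For $i=0$ we get an extension
$$1\to M\to\pi_0\Gamma_s\to\mathrm{Stab}(\kappa)\to1$$
with $M$ finitely generated abelian. The rational extension has kernel $M\otimes\mathbb Q$. We prove (a)–(c) for $\pi_0\Gamma_s\to\pi_0\Gamma_s^{\mathbb Q}$ by induction on $s$. Part (a) is immediate.

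For (b), let $g\in\pi_0\Gamma_s^{\mathbb Q}$. After replacing $g$ by a power, its image at the previous stage is $\rho(f)$ for some $f\in\pi_0\Gamma_{s-1}$. The classes $f^a\kappa-\kappa$ all lie in the finite torsion subgroup of $h_s^{s+1}$, so a power of $f$ fixes $\kappa$. After passing to a further power, we may thus write $g=x\,\rho(\tilde f)$ with $x\in M\otimes\mathbb Q$ and $\tilde f\in\pi_0\Gamma_s$.

Let $\Lambda$ be the image of $M$ in $M\otimes\mathbb Q$. Choose $a\ge1$ with $ax\in\Lambda$, and $b\ge1$ such that $\tilde f^b$ acts trivially on the finite group $a^{-1}\Lambda/\Lambda$. Then
$$g^{ab}=(x+\tilde fx+\dots+\tilde f^{ab-1}x)\,\rho(\tilde f)^{ab},$$
and the sum lies in $\Lambda$. This proves (b).

For (c), suppose a divisible group acts linearly on a finite-dimensional rational vector space. The orders of the roots of unity that can occur as eigenvalues divide a fixed integer $b$. Every element is a $b$th power, so no root of unity other than $1$ occurs. Hence $1+f+\dots+f^{a-1}$ is invertible for every element $f$ and every $a\ge1$.

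It follows that $f$ fixes the rational class $\kappa$ whenever $f^a$ does. So the rational stabiliser is divisible. Apply the same observation to its action on $M\otimes\mathbb Q$. The formula
$$(yf)^a=(y+fy+\dots+f^{a-1}y)f^a$$
then shows that $\pi_0\Gamma_s^{\mathbb Q}$ is divisible. It is torsion-free, as an extension of torsion-free groups.

Given a descending chain of divisible subgroups, their images at the previous stage stabilise by induction. Their intersections with $M\otimes\mathbb Q$ are divisible, because the quotient is torsion-free. These intersections are thus subspaces, so they also stabilise. This proves (c).

Finally, fix $i$. By (F2) and the finiteness of the Fulton–MacPherson pairs, the map
$$\mathrm{Map}(E_{\le k},E_{\le k})\to\mathrm{Map}(E_{\le k},Q_s)\simeq\mathrm{Map}(Q_s,Q_s)$$
is $(i+1)$-connected for large $s$. The same holds rationally. By (F1), a degree one endomorphism is an equivalence and acts trivially on rational homotopy groups. The rationally trivial automorphisms of a finitely generated abelian group form a finite group. Hence $\pi_iG_k^{\mathbb Q}=\pi_i\Gamma_s^{\mathbb Q}$, and $\pi_i\Gamma_s$ has finite index in $\pi_iG_k$. The lemma follows. ∎

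**Proposition 6.2.** For $0\le i\le d-2$, the tower $(\pi_iG_k)_k$ is Mittag-Leffler if and only if $i+1$ is not critical.

*Proof.* Images of divisible groups are divisible. So the rational towers are Mittag-Leffler in all degrees, by Lemma 6.1(c). Therefore $\pi_iG^{\mathbb Q}=\lim_k\pi_iG_k^{\mathbb Q}$, and this limit surjects onto the stable images.

Suppose $i+1$ is not critical. The limit is trivial by (1). So for each $k$ there is $l$ such that $\pi_iG_l^{\mathbb Q}\to\pi_iG_k^{\mathbb Q}$ is trivial. By Lemma 6.1(a), the image of $\pi_iG_l$ in $\pi_iG_k$ is finite. Hence the images stabilise.

Suppose $i+1$ is critical and the tower is Mittag-Leffler. By (1), there is an element $g\in\pi_iG^{\mathbb Q}$ whose image $g_k$ at some stage $k$ is nontrivial. Choose $l$ so that the image of $\pi_iG_l$ in $\pi_iG_k$ is stable.

By Lemma 6.1(b), some positive power $g_l^a$ comes from $\pi_iG_l$. So $g_k^a$ comes from the stable image in $\pi_iG_k$. It therefore comes from $\lim_k\pi_iG_k$, and hence from $\pi_iG$. But $g_k^a\ne1$ by Lemma 6.1(c). This contradicts §5.4. ∎

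**Proof of Theorem A.** We argue as in Wilkerson's classification of spaces with the same $n$-type for all $n$ [Wk]. Reduced operads form the limit of their truncated versions. So the operads in question form the $\infty$-groupoid $\lim_kB\mathrm{Aut}(E_{\le k})$, whose set of components is
$${\lim_k}^1\ \pi_0\mathrm{Aut}(E_{\le k}).$$
A reflection identifies this tower of countable groups with $(\pi_0G_k\rtimes\mathbb Z/2)_k$. By Proposition 6.2, it fails to be Mittag-Leffler exactly when $1$ is critical, that is, when $d\equiv3\pmod4$. Now apply (F4). ∎

**Proof of Theorem B.** By the Milnor sequence, the kernel is $\lim^1_k\pi_{i+1}G_k$. By Proposition 6.2 and (F4), it is uncountable if $i+2$ is critical and trivial otherwise. For $0\le i\le d-3$, this condition is equivalent to $i+d\equiv2\pmod4$. Such an $i$ exists for every $d\ge5$, and $i=0$ works for $d=6,10,14,\dots$. ∎

## 7. Algebras and tensor products

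**Proof of Corollary C(1).** For each $k$, the zigzag
$$P\to R_kP\simeq R_kE\leftarrow E\tag{2}$$
consists of equivalences in arities at most $k$. It identifies the arity restrictions of $P$ and $E$ in the sense of [Ba]. It also identifies their partition complexes, since the partition complex of a $k$-ary operation depends only on arities at most $k$.

Barkan's theorem says that $\mathrm{Mon}_O(\mathcal C)\to\mathrm{Mon}^{\le k}_O(\mathcal C)$ is an equivalence when the partition complexes of $O$ in arities above $k$ are sufficiently connected relative to $n$. He also shows that, for $O=E$, their connectivity tends to infinity with the arity. So for large $k$,
$$\mathrm{Mon}_P(\mathcal C)\simeq\mathrm{Mon}_P^{\le k}(\mathcal C)\simeq\mathrm{Mon}_E^{\le k}(\mathcal C)\simeq\mathrm{Mon}_E(\mathcal C).\qquad∎$$

The interaction of truncation with tensor products is studied in [KK2, Li]. We include a proof of the case we need.

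**Lemma 7.1.** If a map $f$ of unital $\infty$-operads is an equivalence on $k$-truncations, then so is $f\otimes E_1$.

*Proof.* Call a unital operad $O$ *$k$-coskeletal* if $O\to R_kO$ is an equivalence. This means that each cube
$$V\mapsto\mathrm{Mul}_O((x_a)_{a\in V};y)$$
is right Kan extended from the subsets with $|V|\le k$. A map of unital operads is an equivalence on $k$-truncations exactly when it induces equivalences on maps into all such $O$. By the tensor–hom adjunction, it suffices to show that the operad $\mathrm{Alg}_{E_1}(O)$ is again unital and $k$-coskeletal.

Embed $O$ fully faithfully in its symmetric monoidal envelope. An operation from algebras $(A_a)_{a\in V}$ to an algebra $A'$ is then an algebra map $\bigotimes_{a\in V}A_a\to A'$. By the end formula for natural transformations, the space of these maps is a limit, naturally in $V$, of products of the spaces
$$\mathrm{Map}\Big(\big(\textstyle\bigotimes_{a\in V}A_a\big)^{\otimes b},A'\Big),\qquad b\ge0.$$

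Each of these is a space of operations of $O$ with inputs $V\times\{1,\dots,b\}$. It is contractible for $V=\varnothing$. It is right Kan extended from $|V|\le k$, because any set of at most $k$ inputs lies over at most $k$ elements of $V$. Both properties are preserved by limits. ∎

**Proof of Corollary C(2).** Tensor (2) with $E_1$. By Lemma 7.1 and the additivity theorem $E_d\otimes E_1\simeq E_{d+1}$ [HA, Theorem 5.1.2.2], the unital operad $P\otimes E_1$ has the same truncations as $E_{d+1}$. In particular it is reduced. Since $d+1\equiv0\pmod4$, Theorem A gives $P\otimes E_1\simeq E_{d+1}$. ∎
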